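\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\G}{\Gamma}
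\newcommand{\vep}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\lcm}{\operatorname{lcm}}

\begin{document}

\title[Products of Two Primes in Thin Orbits]{Products of Exactly Two Primes in Every Thin Orbit with a Cusp}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 11N32, 11N36; Secondary: 20H10, 11R44}
\keywords{Affine Sieve, Thin Groups, Parity Barrier, Bilinear Forms}

\begin{abstract}
Let $\G$ be any non-elementary subgroup of $\SL_2(\Z)$ containing a parabolic element. We show that $c^2+d^2$ is a product of exactly two primes for a Zariski dense set of points $(c,d)$ in the orbit $(0,1)\G$. In fact there are at least $T^{1/2+\eta}$ such points with $c^2+d^2<T$, where $\eta=\eta(\G)>0$. The same holds for every irreducible binary quadratic form, on every orbit without a local obstruction, and with any prescribed number $r\ge2$ of prime factors. Nothing is assumed about the dimension of the limit set or the size of the spectral gap, so the whole orbit may have fewer than $T^{1/2+\vep}$ points. The parity barrier is overcome by a power-saving bilinear estimate, which we prove by the trace method.
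\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A sieve can bound the number of prime factors of the members of a sequence, but by itself it cannot decide whether that number is even or odd. Passing this parity barrier usually requires an estimate for bilinear forms, and such estimates become harder as the sequence gets thinner. The celebrated examples $a^2+b^4$ \cite{FI} and $a^3+2b^3$ \cite{HB} have about $T^{3/4}$ and $T^{2/3}$ members up to $T$; see \cite{Me} for Gaussian primes in other sparse sets.

Our goal is to pass the parity barrier on orbits of thin groups, including orbits with fewer than $T^{1/2+\vep}$ members. The setting is that of Bourgain, Gamburd, and Sarnak.

\begin{theorem}[\cite{BGS}]
Let $\Or\subset\Z^2$ be a nonzero orbit of a non-elementary group $\G\subset\SL_2(\Z)$, and let $f$ be a nonzero integral polynomial. For some $R<\infty$, the points of $\Or$ at which $f$ has at most $R$ prime factors are Zariski dense.
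\end{theorem}

Kontorovich \cite{Ko} made $R$ explicit for $f(c,d)=c^2+d^2$ and $\Or=(0,1)\G$, when $\G$ is finitely generated and has a cusp at infinity. Let $\delta$ be the Hausdorff dimension of the limit set. He showed that $\Or$ has $\asymp T^{\delta}$ points with $c^2+d^2<T$, and that $R=25$ is admissible when $\delta>149/150$. Kontorovich and Oh \cite{KO} dispensed with the cusp, and Bourgain and Kontorovich \cite{BK1} reached $R=4$ for $\delta$ sufficiently close to $1$.

As observed in \cite{Ko}, an orbit with a cusp contains arithmetic progressions, along which $f$ is a quadratic polynomial. Iwaniec's theorem \cite{Iw,LO} therefore gives $R=2$, on a smaller set of points. All of these are sieve results. In particular, the last one says that there are infinitely many primes or infinitely many products of two primes, without proving either statement. We prove the second statement for every group with a cusp.

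We need some notation. Vectors are rows, $|x|$ is the Euclidean length, and $\Or=v_0\G$ with $v_0\in\Z^2$. The pair $(\Or,f)$ is \emph{primitive} if for every $q\ge1$ there is an $x\in\Or$ with $(f(x),q)=1$. Put
\[
\Or_r(T):=\{x\in\Or \;:\; |x|^2<T,\ |f(x)|\text{ is a product of $r$ distinct primes}\}.
\]

\begin{theorem}[Main Theorem]\label{main}
Let $\G\subset\SL_2(\Z)$ be a non-elementary group containing a parabolic element, and let $\Or=v_0\G$. Let $f$ be an integral binary quadratic form, irreducible over $\Q$, such that $(\Or,f)$ is primitive. For every $r\ge2$ there is an $\eta=\eta(\Or,f,r)>0$ such that
\begin{equation}\label{mainbound}
|\Or_r(T)|\ge T^{1/2+\eta}
\end{equation}
for all sufficiently large $T$.
\end{theorem}

A plane curve has $O(T^{1/2})$ integer points with $|x|^2<T$, so the points produced are Zariski dense. In the situation of \cite{Ko} we have $f(v_0)=1$, and primitivity is automatic.

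\begin{corollary}
Let $\G$ be as in the Main Theorem. Then $c^2+d^2$ is a product of exactly two primes for a Zariski dense set of $(c,d)\in(0,1)\G$. Moreover, for some $\eta>0$ and all large $T$, the M\"obius function $\mu(c^2+d^2)$ takes each of the values $\pm1$ at $T^{1/2+\eta}$ or more orbit points with $c^2+d^2<T$.
\end{corollary}

\begin{remark}
The number $1/2$ in \eqref{mainbound} cannot be replaced by any larger absolute constant. Indeed, let
\begin{equation}\label{AB}
A=\begin{pmatrix}1&m\\0&1\end{pmatrix},\qquad
B=\begin{pmatrix}1&0\\m&1\end{pmatrix},\qquad \G_m=\langle A,B\rangle .
\end{equation}
Then $\delta(\G_m)\to1/2$ as $m\to\infty$ \cite{Be}. On the other hand, \eqref{mainbound} gives more points than there are on any finite union of the progressions to which Iwaniec's theorem applies.
\end{remark}

\begin{remark}
We do not prove the case $r=1$, and for $r\ge 2$ we do not reach the expected exponent $\delta$. Our bilinear estimate concerns two factors of nearly equal size, which is not enough to detect primes. For comparison, see \cite{GMPP}, where primes $n^2+h\le T$ are counted for almost all $h\le T^{1/2-o(1)}$.
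\end{remark}

The proof has three ingredients.
\begin{enumerate}
\item Group theory. In suitable coordinates, $\Or$ meets the line with first coordinate $c$ in a union of progressions $d \bmod mc$. For almost all $c$ in a fixed progression, we show that these residue classes carry a weight which is equidistributed modulo every divisor of $c$, with a power saving. There may be only $c^{\vep}$ such classes.
\item A bilinear estimate. Write $x=zv$ in the splitting field of $f$. Then $c$ becomes the determinant of two lattice vectors, and $d \bmod c$ is read off from their inner product. We show that the weight in (1) can be replaced by $1$ in any bilinear form in $z$ and $v$, when $c$ is at most a small power of $T$.
\item Harmonic analysis. It remains to count products $zv$ in an extremely narrow sector. We move the sector by a second parabolic element and apply van der Corput's method.
\end{enumerate}

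These steps have the following antecedents. Progressions and forms coming from unipotent subgroups are used to represent integers by thin groups in \cite{Sa,BK2,Zh}. The passage from bilinear forms in Gaussian integers to determinants is familiar from \cite{FoI,FI}. Our use of high traces follows the idea of Helfgott and Radziwi\l\l\ \cite{HR}, developed further in \cite{Pi,OAI}. High moments of an operator on primitive lattice vectors, computed by averaging over a frame, appear in recent work on shifted primes; see \cite{JLL} and the references there. In those papers the edges of the graph come from small prime divisors of the vertices. A product of two large primes has none. Here the edges come instead from the residue classes in (1), so the degree is a power of $T$ and a moment of bounded order suffices.

The paper is arranged as follows. In \S2 we normalize the orbit and state the results we quote. In \S3 we prove the bilinear estimate, and in \S4 we construct the weights. The Main Theorem is proved in \S5. Two routine lemmas are proved in the Appendices.

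\section{Background Material}

We write $[x,y]=x_1y_2-x_2y_1$ and $e(t)=e^{2\pi it}$. The divisor function is $\tau$, the Ramanujan sum modulo $q$ is $\fc_q$, and
\[
\varphi_2(q)=q^2\prod_{p\mid q}(1-p^{-2})
\]
is the number of primitive vectors modulo $q$. Implied constants may depend on $\Or$, $f$, $r$, and other parameters that have been fixed.

\subsection{Normalizing the orbit}

The matrices \eqref{AB} act by
\[
(c,d)A=(c,d+mc),\qquad (c,d)B=(c+md,d).
\]
The next lemma is proved in Appendix \ref{appA}.

\begin{lemma}\label{normal}
Under the hypotheses of the Main Theorem, there are a matrix $\beta\in\GL_2(\Q)$, an even integer $m\geq2$, and a primitive vector $u_0=(c_0,d_0)$ with positive entries prime to $m$, such that:
\begin{enumerate}
\item $(u_0\G_m)\beta\subset\Or$;
\item the form $u\mapsto f(u\beta)$ has coefficients in $\Z[1/m]$, and its discriminant is a unit of $\Z[1/m]$;
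\item on $u_0+m\Z^2$ this form takes integer values prime to $m$.
\end{enumerate}
\end{lemma}

The matrix $\beta$ changes lengths by a bounded factor. So from now on we write $f$ for the new form, and put
\[
\Or:=u_0\G_m\ \subset\ \cL:=u_0+m\Z^2 .
\]
Let $\langle\cdot,\cdot\rangle$ be the symmetric bilinear form with $\langle x,x\rangle=f(x)$. Its values on $\Z^2$ lie in $\Z[1/m]$, so they can be reduced modulo any integer prime to $m$.

\subsection{Expansion and lattice point counting}

We use two spectral results. In neither case does the size of the gap matter.

\begin{theorem}[\cite{BV}]\label{expander}
Let a finite symmetric set generate a Zariski dense subgroup $\Lambda\subset\SL_2(\Z)$. The Cayley graphs of $\Lambda \bmod q$ with respect to this set form a family of expanders, as $q$ runs over all positive integers.
\end{theorem}

\begin{theorem}[{\cite[Theorem 3.2]{NS}}]\label{count}
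There are $\theta>0$ and a function $V(Z)\asymp Z^2$ such that, uniformly in $q\geq1$ and $g_0\in\SL_2(\Z/q\Z)$,
\[
\#\{g\in\SL_2(\Z):\|g\|\le Z,\ g\equiv g_0\ (q)\}
=V(Z)\left(\frac1{|\SL_2(\Z/q\Z)|}+O(Z^{-\theta})\right).
\]
\end{theorem}

\subsection{Primes in a quadratic field}\label{field}

Write $f(c,d)=\lambda(c+d\omega)(c+d\bar\omega)$, where $\lambda\in\Q$ and $K=\Q(\omega)$ is a quadratic field with ring of integers $\fo$. Identify $(c,d)\in\Q^2$ with $c+d\omega\in K$. Then $f=\lambda N$, where $N$ is the norm, and
\[
[x,y]=\frac{\bar xy-x\bar y}{\omega-\bar\omega},\qquad
\langle x,y\rangle=\frac\lambda2(\bar xy+x\bar y).
\]
Hence
\begin{equation}\label{adjoint}
[zx,y]=[x,\bar zy],\qquad \langle zx,y\rangle=\langle x,\bar zy\rangle .
\end{equation}

For $x=(c,d)$ with $c>0$ and $d/c$ small, define the angle
\[
\vt(x):=\frac1{\omega-\bar\omega}\log\frac{c+d\omega}{c+d\bar\omega}.
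\]
This is a real analytic function of $t=d/c$, equal to $t+O(t^2)$. Let $\cC(\rho)$ be the sector about $(1,0)$ given by $|\vt|<\rho$. Fix $\rho>0$ so small that, for $x,y\in\cC(5\rho)$ with $\vt(x)\neq\vt(y)$,
\begin{equation}\label{angle}
N(x)\asymp|x|^2,\qquad 0<\frac{[x,y]}{\vt(y)-\vt(x)}\asymp|x||y| .
\end{equation}
We have $\vt(\bar x)=-\vt(x)$. If $|\vt(x)|+|\vt(y)|<5\rho$, then $xy\in\cC(5\rho)$ and $\vt(xy)=\vt(x)+\vt(y)$.

\begin{theorem}[Coleman \cite{Co1,Co2}; see also \cite{Du}]\label{primes}
There is an $\vep_0>0$ with the following property. Fix a fractional ideal $\fa$, an integer $q\ge1$, and $x_0\in\fa$ with $x_0\fa^{-1}$ prime to $q$. Let $Z$ be large, and let $I\subset(-5\rho,5\rho)$ be any interval with $|I|\ge Z^{-\vep_0}$. Then the number of $x\in(x_0+q\fa)\cap\cC(5\rho)$ such that
\[
Z^2\le N(x)\le2Z^2,\qquad \vt(x)\in I,\qquad N(x)/N\fa\text{ is prime}
\]
is $\gg|I|Z^2/\log Z$.
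\end{theorem}

This is the prime ideal theorem for small sectors, written in terms of elements. For totally positive $x\in x_0+q\fa$, the ideals $x\fa^{-1}$ run through a narrow ray class modulo $q$, on which the argument of the basic Hecke character is an affine function of $\vt(x)$. Prime ideals of degree two are negligible.

To apply it to $f$, note that for $p\nmid m$ the lattice $\Z_p^2$ is a module over $\Z_p[\lambda\omega]$. This order has unit discriminant and so is maximal. Let $\fa$ be the fractional ideal which equals $\Z_p^2$ at each $p\nmid m$, and is generated by $u_0$ at each $p\mid m$. At every prime, $f$ is integral on the completion of $\fa$ and takes a unit value there. Thus $N\fa=1/|\lambda|$, that is, $|f(x)|=|N(x)|/N\fa$. Fix a power $m_1$ of $m$ so large that
\begin{equation}\label{m1}
m_1\fa\subset m\Z^2,\qquad m_1\fo\cdot\Z^2\subset m\Z^2 .
\end{equation}
Then $u_0+m_1\fa\subset\cL$. Every $z\in1+m_1\fo$ lies in $\Z^2$, and multiplication by $z$ or $\bar z$ preserves both $\Z^2$ and $\cL$.

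\section{The Main Estimate}

Consider pairs $P,Q\in\Z^2$ of length $\asymp Z$ with $0<[P,Q]\le H$. There are $O(Z^2H)$ such pairs with $P$ primitive. We wish to impose on them a sparse condition on $\langle P,Q\rangle$ modulo $[P,Q]$. The following is all that we need to know about the condition.

\begin{definition}\label{flat}
Let $0<\kappa<1$ and $1\le c\le H$. A function $\nu:\Z/c\Z\to[0,\infty)$ is \emph{$(H,\kappa)$-flat} if it is supported on the units and, for every $h\mid c$ and every unit $t$ modulo $h$,
\[
\Bigg|\frac{\varphi(h)}{\varphi(c)}\sum_{\substack{d \bmod c\\ d\equiv t\,(h)}}\nu(d)-1\Bigg|\le hH^{-\kappa}.
\]
\end{definition}

Taking $h=c$ gives $|\nu-1|\le H^{1-\kappa}$ on the units. A flat function remains flat when its argument is multiplied by a unit.

Throughout this section, $\cG$ is a set of positive integers $c\le H$ prime to $m$, and for each $c\in\cG$ we are given an $(H,\kappa)$-flat function $\nu_c$ modulo $c$. Put
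\[
\Phi_c(t):=\nu_c(t)-\one_{(t,c)=1}\quad(c\in\cG),\qquad \Phi_c:=0\quad(c\notin\cG).
\]

\begin{theorem}[Main Estimate]\label{bilinear}
For every $\kappa\in(0,1)$ there is a number $E(\kappa)$ with the following property. Let $Z\ge H^{E(\kappa)}$. Let $\alpha_P,\beta_Q$ be complex numbers of modulus at most $1$, supported on vectors of $\Z^2$ whose length lies in $[Z/C_0,C_0Z]$. Then
\begin{equation}\label{bil}
\sum_{P,Q}\alpha_P\beta_Q\,\Phi_{[P,Q]}\big(\langle P,Q\rangle\big)\ll_{\kappa,C_0}Z^2H^{1-\kappa^2/4}.
\end{equation}
\end{theorem}

The sum only connects nearly parallel vectors, so it breaks up into blocks of $O(H)$ vectors. We shall write the vectors of a block as $yg$, where $y$ is small and $g\in\SL_2(\Z)$, and treat $g$ as random.

Accordingly, give $\SL_2(\widehat\Z)$ its Haar probability measure, and let $\E_h$ denote conditional expectation given $g \bmod h$. This is the average over the principal congruence subgroup of level $h$. By the Chinese Remainder Theorem,
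\begin{equation}\label{commute}
\E_h\E_{h'}=\E_{(h,h')}.
\end{equation}
An \emph{edge function of level $c\in\cG$} is a function
\[
F(g)=\Phi_c\big(\langle yg,y'g\rangle\big),
\]
where $y,y'\in\Z^2$ are primitive and $[y,y']=c$. It depends only on $g \bmod c$.

\begin{lemma}\label{oneedge}
If $F$ is an edge function of level $c$ and $h\mid c$, then
\[
|\E_hF|\le hH^{-\kappa},\qquad \E_h|F|\le3h^{1-\kappa}.
\]
\end{lemma}

\begin{proof}
Complete $y$ to a basis $y,y^*$ of determinant $1$. Then $y'=\ell y+cy^*$ with $(\ell,c)=1$, so $F(g)=\Phi_c(\ell f(yg))$. Given $g \bmod h$, the vector $yg$ is uniformly distributed over the primitive vectors modulo $c$ lying above a fixed vector modulo $h$. In particular $\ell f(yg)$ lies in a fixed class $t$ modulo $h$. If $t$ is not a unit then $F=0$.

Otherwise, we claim that all units modulo $c$ in the class $t$ are equally likely values of $\ell f(yg)$. It suffices to check this when $c$ is a power of a prime $p$. Since $p\nmid m$, the prime $p$ is odd and $f$ is nondegenerate modulo $p$. So the gradient of $f$ is nonzero modulo $p$ at every primitive vector, and if $p\mid h$ the claim follows from Hensel's lemma. If $h=1$, we use in addition that a nondegenerate binary form over $\mathbb F_p$ represents all nonzero elements equally often.

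Hence there is a number $\varrho\in[0,1]$ such that $\E_hF$ and $\E_h|F|$ are $\varrho$ times the averages of $\nu_c-1$ and $|\nu_c-1|$ over the units in the class $t$. By flatness, the first average has modulus at most $hH^{-\kappa}$. Since $|\nu_c-1|\le\nu_c+1$ and $h\le H$, the second is at most $2+hH^{-\kappa}\le3h^{1-\kappa}$.
\end{proof}

Edge functions of pairwise coprime levels are independent. The next proposition shows that a power is saved for every edge, even in the presence of common factors.

\begin{proposition}\label{manyedges}
Let $F_1,\dots,F_n$ be edge functions of levels $c_1,\dots,c_n$. Then
\[
|\E\,F_1\cdots F_n|\le\big(3H^{-\kappa^2/2}\big)^n\,\Pi,\qquad
\Pi:=\frac{c_1\cdots c_n}{\lcm(c_1,\dots,c_n)}.
\]
Moreover
\begin{equation}\label{Pisum}
\sum_{c_1,\dots,c_n\le H}\Pi\ll_nH^{n+1}.
\end{equation}
\end{proposition}

\begin{proof}
Put
\[
h_i=\big(c_i,\lcm_{j<i}c_j\big),\qquad k_i=\big(c_i,\lcm_{j\ne i}c_j\big).
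\]
Then $\prod h_i=\Pi$ and $\prod k_i\le\Pi^2$. To see this, let $a_1\ge a_2\ge\cdots$ be the exponents of a prime in the $c_i$, in decreasing order. Its exponent in $\Pi$ and in $\prod h_i$ is $\sum_{i\ge2}a_i$, and its exponent in $\prod k_i$ is $a_2+\sum_{i\ge2}a_i$.

The product of the factors other than $F_i$ depends only on $g$ modulo $\lcm_{j\ne i}c_j$. By \eqref{commute}, replacing $F_i$ by $\E_{k_i}F_i$ does not change the expectation. The new factor still depends only on $g \bmod c_i$, so we may do this for each $i$ in turn. Lemma \ref{oneedge} gives
\begin{equation}\label{bound1}
|\E\,F_1\cdots F_n|\le\prod_i k_iH^{-\kappa}\le\Pi^2H^{-n\kappa}.
\end{equation}

Alternatively, take absolute values and condition on $g$ modulo $\lcm_{j<n}c_j$. This replaces $|F_n|$ by $\E_{h_n}|F_n|\le3h_n^{1-\kappa}$. Repeating with $F_{n-1},\dots,F_1$, we get
\begin{equation}\label{bound2}
|\E\,F_1\cdots F_n|\le3^n\Pi^{1-\kappa}.
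\end{equation}
Take the geometric mean of \eqref{bound1} and \eqref{bound2} with weights $\kappa/(1+\kappa)$ and $1/(1+\kappa)$. The exponent of $\Pi$ becomes $1$, and that of $H$ becomes $-n\kappa^2/(1+\kappa)\le-n\kappa^2/2$. This is the first assertion.

For \eqref{Pisum}, write $\Pi=\prod h_i$ and sum over $c_n,\dots,c_1$ in this order, using $\sum_{c\le H}(c,L)\le H\tau(L)$ and the divisor bound for $L\le H^n$.
\end{proof}

\begin{proof}[Proof of the Main Estimate]
We may assume that $H$ is large. We may also assume that $P$ and $Q$ are primitive. Indeed, if $[P,Q]\in\cG$, a prime dividing $P$ or $Q$ divides both $[P,Q]$ and $\langle P,Q\rangle$, and the term vanishes. Let $\mathcal A$ be the set of primitive vectors with length in $[Z/C_0,C_0Z]$.

Divide the circle $\R/\pi\Z$ of directions into $M\asymp Z^2/H$ equal arcs of length at least $2C_0^2H/Z^2$. If $P,Q\in\mathcal A$ and $|[P,Q]|\le H$, then their directions lie in the same arc or in adjacent arcs.

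For each arc $I$ containing the direction of a vector of $\mathcal A$, choose one such vector $P_I$. Complete it to a matrix $g_I\in\SL_2(\Z)$ with first row $P_I$ and second row $\xi P_I+O(1/Z)$, where $|\xi|\le1/2$. The matrices $g_I$ are distinct, and $\|g_I\|\ll Z$. If $Q=yg_I\in\mathcal A$ has direction in $I$ or in an adjacent arc, then
\[
y_2=[P_I,Q]\ll H,\qquad Q=(y_1+\xi y_2)P_I+O(H/Z).
\]
So $|y_1+\xi y_2|\asymp1$, and this remains true when $\xi$ is rounded to the nearest multiple $\xi_I$ of $H^{-2}$. Thus $y\in V_{\xi_I}$, where for a suitable constant $C$,
\[
V_\xi:=\{y\in\Z^2\text{ primitive}:|y_2|\le CH,\ C^{-1}\le|y_1+\xi y_2|\le C\}.
\]
We have $|V_\xi|\ll H$. Given $y\in V_\xi$ and $c\in\Z$, only $O(1)$ vectors $y'\in V_\xi$ satisfy $[y,y']=c$, because any two of them differ by an integer multiple of $y$.

Define the real matrix
\[
\mathsf M_\xi(g):=\Big(\Phi_{[y,y']}\big(\langle yg,y'g\rangle\big)\Big)_{y,y'\in V_\xi}.
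\]
The terms of \eqref{bil} in which $P$ has direction in $I$ contribute $O(H\|\mathsf M_{\xi_I}(g_I)\|)$, where the norm is the operator norm. Let $k=\lceil10/\kappa^2\rceil$. By H\"older's inequality and positivity, the sum \eqref{bil} is
\begin{equation}\label{holder}
\ll HM^{1-1/2k}\Bigg(\sum_\xi\ \sum_{\|g\|\le CZ}\tr\big(\mathsf M_\xi(g)\mathsf M_\xi(g)^t\big)^k\Bigg)^{1/2k}.
\end{equation}
Here $\xi$ takes $O(H^2)$ values, and $g$ now runs over the whole ball in $\SL_2(\Z)$.

Expand the trace as a sum over closed walks of length $2k$ in $V_\xi$. Each nonzero term is a product $\Psi$ of $2k$ edge functions, and each tuple of levels $(c_1,\dots,c_{2k})$ comes from $O(H)$ walks. The function $\Psi$ is bounded by $H^{2k}$, and depends only on $g$ modulo an integer $q\le H^{2k}$. Theorem \ref{count} gives
\[
\sum_{\|g\|\le CZ}\Psi(g)\ll Z^2|\E\Psi|+Z^{2-\theta}H^{8k}.
\]
Take $E(\kappa)=\max(2,11k/\theta)$. Then the second term, summed over all $O(H^{2k+1})$ walks, is $O(Z^2)$. By Proposition \ref{manyedges}, the sum over $g$ in \eqref{holder} is therefore
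\[
\ll Z^2\cdot H\cdot H^{-k\kappa^2}\cdot H^{2k+1}.
\]
Since $Z^2\asymp MH$, the expression \eqref{holder} is
\[
\ll HM\big(H^{5+2k-k\kappa^2}\big)^{1/2k}\ll Z^2H^{1-\kappa^2/2+5/2k}\le Z^2H^{1-\kappa^2/4}.\qedhere
\]
\end{proof}

\section{Preliminaries on the Orbit}

In this section we show that the orbit supports flat weights.

\begin{proposition}\label{weights}
There is a $\kappa\in(0,1)$ such that the following holds for all large $H$. For all but $O(H^{1-\kappa})$ of the positive integers $c\le H$ with $c\equiv c_0\ (m)$, there is an $(H,\kappa)$-flat function $\nu_c$ modulo $c$ such that
\begin{equation}\label{support}
d\equiv d_0\ (m)\ \text{ and }\ \nu_c(d)>0\quad\Longrightarrow\quad(c,d)\in\Or .
\end{equation}
\end{proposition}

\subsection{A random point of the orbit}

What matters in the next lemma is that the exponent in (1) exceeds $1$. This is a form of Beardon's theorem \cite{Be} that a cusp forces $\delta>1/2$.

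\begin{lemma}\label{random}
There is a $\sigma\in(0,1/2]$ such that, for every large integer $U$, there is a random vector $u=(a,b)\in\Or$ with $0<a<b\le U$ and the following properties.
\begin{enumerate}
\item For all $q\le U$ and all $y$, we have $\Pb(u\equiv y\ (q))\ll q^{-1-\sigma}$.
\item For all $q$ prime to $m$ and all $y$ primitive modulo $q$,
\[
\Pb(u\equiv y\ (q))=\frac1{\varphi_2(q)}+O(U^{-\sigma}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cS=\{B^kA^l:k,l\ge1,\ kl\le R\}$. Each element of $\cS$ multiplies the maximum norm of a vector by at most $L:=4m^2R$, whereas $|\cS|\sim R\log R$. So we can fix $R\ge2$ and $\sigma\in(0,1/2]$ with $|\cS|\ge L^{1+\sigma}$.

Let $s_1,s_2,\dots$ be independent and uniform in $\cS$, and put $u_i=u_0s_1\cdots s_i$. Take $u=u_n$, where $n$ is maximal with $\|u_0\|_\infty L^n\le U$. For $i\ge1$, the entries of $u_i$ are positive and the second is the larger. The Euclidean algorithm recovers $s_i,\dots,s_1$ from $u_i$, so $u_i$ is uniform on a set of $|\cS|^i$ vectors.

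For (1), we may assume $q\ge\|u_0\|_\infty$. Let $i\le n$ be maximal with $\|u_0\|_\infty L^i\le q$. The values of $u_i$ are distinct modulo $q$. Conditioning on $s_{i+1},\dots,s_n$, we see that the probability is at most $|\cS|^{-i}\ll q^{-1-\sigma}$.

For (2), note that $\cS^{-1}\cS$ contains
\[
(BA)^{-1}BA^2=A\qquad\text{and}\qquad(BA)^{-1}B^2A=A^{-1}BA.
\]
So it generates $\G_m$, which is Zariski dense and maps onto $\SL_2(\Z/q\Z)$ when $(q,m)=1$. Let $\mathcal T$ be the average over $\cS$, acting on functions of mean zero on the primitive vectors modulo $q$. Theorem \ref{expander}, applied to the positive operator $\mathcal T^*\mathcal T$, gives $\|\mathcal T\|\le\lambda_0$ for some $\lambda_0<1$ independent of $q$. The error in (2) is at most $\lambda_0^n$. This is $O(U^{-\sigma})$ after decreasing $\sigma$.
\end{proof}

\subsection{Proof of Proposition \ref{weights}}

Let $U=\lfloor H^{1/10}\rfloor$, and let $u=(a,b)$ be as in Lemma \ref{random}. For $c\equiv c_0\ (m)$, for $h\mid c$, and for $t$ modulo $h$, put
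\[
W(c;h,t):=\E\big[b\,\one_{c\equiv a\,(b)}\one_{b\equiv t\,(h)}\big].
\]
Define
\[
\fS(c):=\prod_{p\nmid m}\Big(1-\frac{\fc_p(c)}{p^2-1}\Big),\qquad
\nu_c(d):=\frac{\varphi(c)}{\fS(c)}W(c;c,d).
\]
The factor of $\fS(c)$ at $p$ is $p/(p+1)$ if $p\mid c$, and $p^2/(p^2-1)$ otherwise. Hence $1/\log H\ll\fS(c)\ll1$.

Suppose that $c\equiv a\ (b)$. Since $(a,b)\equiv(c_0,d_0)\ (m)$ and $(b,m)=1$, we have $c\equiv a\ (mb)$. Applying a power of $B$ gives $(c,b)\in\Or$; in particular $b$ is prime to $c$. Applying a power of $A$ gives $(c,d)\in\Or$ for all $d\equiv b\ (mc)$. So $\nu_c$ is supported on the units and satisfies \eqref{support}.

Put $G=U^{\sigma^2/20}$. We shall prove that for all but $O(HG^{-\sigma/3})$ values of $c$,
\begin{equation}\label{goal}
W(c;h,t)=\frac{\fS(c)}{\varphi(h)}+O(G^{-\sigma/4})
\quad\text{for all $h\mid c$ and all units $t \bmod h$.}
\end{equation}
The average in Definition \ref{flat} equals $\varphi(h)W(c;h,t)/\fS(c)$. So \eqref{goal} proves the proposition, with $\kappa=\sigma^3/2000$.

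If $h>U$, the conditions in $W$ determine $b$ and then $a$. Lemma \ref{random}(1) with $q=U$ gives $W\ll U^{-\sigma}$. As $1/\varphi(h)\ll U^{-1/2}$, this proves \eqref{goal} for such $h$.

Now let $h\le U$. Using $b\one_{b\mid n}=\sum_{q\mid b}\fc_q(n)$, write
\[
W=\sum_qW_q,\qquad W_q:=\E\big[\one_{q\mid b}\one_{b\equiv t\,(h)}\fc_q(c-a)\big].
\]
Only $q\le U$ with $(q,hm)=1$ contribute. Let $W^\sharp$ and $W^\flat$ be the sums over $q\le G$ and $q>G$ respectively.

\emph{Small $q$.} If $h>U^{\sigma/2}$, then summing Lemma \ref{random}(1) over $a \bmod h$ gives $\Pb(b\equiv t\ (h))\ll h^{-\sigma}$. So $W^\sharp\ll G^2h^{-\sigma}\le G^{-1}$, and also $1/\varphi(h)\ll G^{-1}$.

If $h\le U^{\sigma/2}$, we apply Lemma \ref{random}(2) modulo $qh$. The class of $b$ is fixed, while $a$ is a unit modulo $q$ and arbitrary modulo $h$. The sum of $\fc_q(c-a)$ over the units $a$ modulo $q$ is $\mu(q)\fc_q(c)$. Hence
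\[
W_q=\frac h{\varphi_2(h)}\cdot\frac{\mu(q)\fc_q(c)}{\varphi_2(q)}+O(q^2hU^{-\sigma}).
\]
The errors sum to $O(G^3U^{-\sigma/2})=O(G^{-1})$. Extending the sum of the main terms to all $q$ prime to $hm$ costs $\ll\sum_{q>G}(q,c)q^{-2}\ll\tau(c)/G$. Since $h\mid c$, the completed sum is
\[
\frac h{\varphi_2(h)}\prod_{p\nmid hm}\Big(1-\frac{\fc_p(c)}{p^2-1}\Big)=\frac{\fS(c)}{\varphi(h)}.
\]
In both cases, and for every $c$, we have shown that
\begin{equation}\label{sharp}
W^\sharp=\frac{\fS(c)}{\varphi(h)}+O\big(\tau(c)G^{-1}\big).
\end{equation}

\emph{Large $q$.} Fix $h\le U$ prime to $m$, and let $c\le H$ run over the progression $c\equiv c_0\ (m)$, $h\mid c$. For $q,q'\le U$ prime to $hm$, orthogonality gives
\[
\sum_c\fc_q(c-a)\fc_{q'}(c-a')=\frac H{hm}\one_{q=q'}\fc_q(a-a')+O(U^4).
\]
Let $(a',b')$ be an independent copy of $(a,b)$. At most one class $t$ contains both $b$ and $b'$, so
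\[
\sum_c\sum_{\substack{t \bmod h\\(t,h)=1}}|W^\flat(c;h,t)|^2
\le\frac Hh\,\E\sum_{\substack{q\mid b,\ q\mid b'\\q>G}}|\fc_q(a-a')|+O(U^6).
\]
Fix $(a,b)$ and $q\mid b$. By Lemma \ref{random}(1), the expectation over $(a',b')$ of $\one_{q\mid b'}|\fc_q(a-a')|$ is
\[
\ll q^{-1-\sigma}\sum_{n \bmod q}(n,q)\le\tau(q)q^{-\sigma}.
\]
Summing over $q\mid b$ with $q>G$, and then over $h$, we obtain
\[
\sum_{\substack{c\le H\\c\equiv c_0\,(m)}}\ \sum_{\substack{h\mid c\\h\le U}}\ \sum_{\substack{t \bmod h\\(t,h)=1}}|W^\flat(c;h,t)|^2
\ll_\vep H^{1+\vep}G^{-\sigma}+U^7\ll H^{1+\vep}G^{-\sigma}.
\]
So, outside a set of $O(HG^{-\sigma/3})$ values of $c$, all the numbers $|W^\flat(c;h,t)|$ are at most $G^{-\sigma/4}$. Together with \eqref{sharp}, this proves \eqref{goal}. \qed

\section{Proof of the Main Theorem}

\subsection{The weighted count}

Let $\kappa$ be as in Proposition \ref{weights}, and fix $E\ge\max(E(\kappa),r,1/\vep_0)$. For large $Z$ put
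\[
H=Z^{1/E},\qquad J=\lfloor H^{\kappa^2/20}\rfloor,\qquad Y=Z/J.
\]
Let $\cG$ be the set of $c\le H$ for which Proposition \ref{weights} supplies $\nu_c$.

With the notation of \S\ref{field}, let
\[
\cV:=\{v\in(u_0+m_1\fa)\cap\cC(2\rho):Z^2\le N(v)\le2Z^2,\ |f(v)|\text{ is prime}\}.
\]
Let $\cZ$ be the set of products $z=z_1\cdots z_{r-1}$, where $z_i\in(1+m_1\fo)\cap\cC(\rho/r)$, and $N(z_i)$ is a prime between $3^iY^{2/(r-1)}$ and $2\cdot3^iY^{2/(r-1)}$. An ideal has $O(1)$ generators in $\cC(\rho)$, so each product arises $O(1)$ times. Theorem \ref{primes} gives
\begin{equation}\label{Zsize}
|\cZ|\gg Y^2(\log Z)^{1-r}.
\end{equation}

Let $z\in\cZ$ and $v\in\cV$. Then $zv\in\cL$ by \eqref{m1}, and $|zv|\asymp YZ$. Moreover
\[
|f(zv)|=N(z_1)\cdots N(z_{r-1})\,|f(v)|
\]
is a product of $r$ distinct primes, all larger than $H$. Our task is to show that $zv$ often lies in $\Or$.

For $J<j\le2J$ put $w_j=(mj,1)$. For $x=(x_1,x_2)$ we have
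\[
xB^{-j}=(c,x_2),\qquad\text{where } c=[x,w_j]=x_1-mjx_2 .
\]
For $x\in\cL$, define $\nu^{(j)}(x)=\nu_c(x_2)$ if $c\in\cG$, and $\nu^{(j)}(x)=0$ otherwise. By \eqref{support},
\begin{equation}\label{inorbit}
\nu^{(j)}(x)>0\quad\Longrightarrow\quad x\in\Or .
\end{equation}
We compare the two sums
\begin{align*}
S&:=\frac1J\sum_{J<j\le2J}\ \sum_{z\in\cZ}\sum_{v\in\cV}\nu^{(j)}(zv),\\
S_0&:=\frac1J\sum_{J<j\le2J}\#\{(z,v)\in\cZ\times\cV:0<[zv,w_j]\le H\}.
\end{align*}

\subsection{Removing the orbit condition}

\begin{lemma}\label{remove}
We have $S=S_0+O(Z^2HJ^{-5})$.
\end{lemma}

\begin{proof}
Fix $j$ and write $w=w_j$. Suppose that $x=zv$ and that $c=[x,w]$ lies in $(0,H]$. Then $c\equiv c_0\ (m)$. Since $x=x_2w+(c,0)$,
\[
f(x)\equiv x_2^2f(w),\qquad\langle x,w\rangle\equiv x_2f(w)\pmod c .
\]
All prime factors of $f(x)$ exceed $H$, so $x_2$ and $f(w)$ are units modulo $c$.

For those $c\in\cG$ modulo which $f(w)$ is a unit, consider the flat function $t\mapsto\nu_c(t/f(w))$. Let $\Phi_c$ be formed from these functions as in \S3. Put $P=v$ and $Q=\bar zw$. These are vectors of $\Z^2$ of length $\asymp Z$, and $z\mapsto Q$ is injective. By \eqref{adjoint}, $c=[P,Q]$ and $\langle x,w\rangle=\langle P,Q\rangle$. Hence, for all $z\in\cZ$ and $v\in\cV$,
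\[
\nu^{(j)}(zv)-\one_{[P,Q]\in\cG}=\Phi_{[P,Q]}\big(\langle P,Q\rangle\big).
\]
By the Main Estimate, the sum of the right side is $O(Z^2H^{1-\kappa^2/4})$, which is $O(Z^2HJ^{-5})$.

It remains to count the pairs for which $c$ is one of the $O(H^{1-\kappa})$ exceptional values. Each $v\in\cV$ is primitive, since $v\equiv u_0\ (m)$ and $|f(v)|$ is prime. So for given $v$ and $c$ there are $O(1)$ vectors $Q$ of length $O(Z)$ with $[v,Q]=c$. The number of these pairs is therefore $O(Z^2H^{1-\kappa})$, which is also acceptable.
\end{proof}

\subsection{The main term}

The sum $S_0$ counts products $zv$ in sectors of width about $H/Z^2$. These are far too narrow for Theorem \ref{primes}. The average over $j$ lets us widen them, by means of the following lemma, proved in Appendix \ref{appB}.

\begin{lemma}\label{vdc}
There is a $\sigma_1\in(0,1)$, independent of $Z$, such that
\[
\frac1J\sum_{J<j\le2J}e\big(t\vt(w_j)\big)\ll J^{-\sigma_1}
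\qquad\text{for }J^{3/2}\le|t|\le Z^{10}.
\]
\end{lemma}

\begin{lemma}\label{mainterm}
We have $S_0\gg Z^2HJ^{-2}(\log Z)^{-r}$.
\end{lemma}

\begin{proof}
Let $\phi(s)=\max(0,1-|s|)$, so that $\widehat\phi(t)=(\sin\pi t/\pi t)^2\ge0$. With a small constant $\vep_1>0$, put
\[
\Delta_1=\vep_1H/Z^2,\qquad\Delta_2=J^{-2},\qquad s_j=\vt(w_j)-\Delta_1,
\]
and for $i=1,2$ put
\[
\Sigma_i:=\frac1{J\Delta_i}\sum_j\sum_{z,v}\phi\Big(\frac{\vt(z)+\vt(v)-s_j}{\Delta_i}\Big).
\]
A nonzero term of $\Sigma_1$ has $0<\vt(w_j)-\vt(zv)<2\Delta_1$. As $|zv||w_j|\asymp Z^2$, it has $0<[zv,w_j]\le H$ by \eqref{angle}, if $\vep_1$ is small enough. Therefore
\begin{equation}\label{S0}
S_0\ge\Delta_1\Sigma_1 .
\end{equation}
Since $\Delta_2\ge Z^{-\vep_0}$, we can apply Theorem \ref{primes} to the sum over $v$ in $\Sigma_2$, for each $j$ and $z$. With \eqref{Zsize}, this gives
\begin{equation}\label{Sigma2}
\Sigma_2\gg Y^2Z^2(\log Z)^{-r}.
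\end{equation}

Let $F_\cZ(t)=\sum_ze(t\vt(z))$ and $F_\cV(t)=\sum_ve(t\vt(v))$. By Fourier inversion,
\begin{equation}\label{diff}
\Sigma_1-\Sigma_2=\int_\R F_\cZ(t)F_\cV(t)\big(\widehat\phi(\Delta_1t)-\widehat\phi(\Delta_2t)\big)\frac1J\sum_je(-ts_j)\,dt .
\end{equation}
Distinct elements of $\cZ$ are not proportional, because their norms are squarefree. By \eqref{angle} their angles are $\gg Y^{-2}$ apart. As $\Delta_i\ge Y^{-2}$,
\[
\int_\R|F_\cZ(t)|^2\,\widehat\phi(\Delta_it)\,dt
=\frac1{\Delta_i}\sum_{z,z'}\phi\Big(\frac{\vt(z)-\vt(z')}{\Delta_i}\Big)\ll Y^4 .
\]
The same argument for $\cV$ gives the bound $Z^4$. By Cauchy--Schwarz,
\begin{equation}\label{L1}
\int_\R|F_\cZ(t)F_\cV(t)|\,\widehat\phi(\Delta_it)\,dt\ll Y^2Z^2\qquad(i=1,2).
\end{equation}

We split \eqref{diff} into three ranges.
\begin{itemize}
\item For $|t|\le J^{3/2}$, both values of $\widehat\phi$ are $1+O(J^{-1})$. By \eqref{L1} this range contributes $O(Y^2Z^2J^{-1})$.
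\item For $J^{3/2}\le|t|\le Z^{10}$, Lemma \ref{vdc} and \eqref{L1} give $O(Y^2Z^2J^{-\sigma_1})$.
\item For $|t|\ge Z^{10}$, the trivial bound is $O(Y^2Z^2\Delta_1^{-2}Z^{-10})=O(1)$.
\end{itemize}
So $\Sigma_1-\Sigma_2\ll Y^2Z^2J^{-\sigma_1}$. Since $J$ grows like a power of $Z$, the lower bound \eqref{Sigma2} also holds for $\Sigma_1$. The lemma follows from \eqref{S0}.
\end{proof}

\subsection{Conclusion}

By Lemmas \ref{remove} and \ref{mainterm}, $S\gg Z^2HJ^{-2}(\log Z)^{-r}$. Flatness gives $\nu^{(j)}\le2H^{1-\kappa}$. So the number of triples $(j,z,v)$ with $\nu^{(j)}(zv)>0$ is
\[
\gg Z^2J^{-1}H^\kappa(\log Z)^{-r}=YZ\,H^\kappa(\log Z)^{-r}.
\]
For each of them, $x=zv$ lies in $\Or$ by \eqref{inorbit}, and $|f(x)|$ is a product of $r$ distinct primes.

Each $x$ comes from $O(1)$ triples. Indeed, $0<x_1-mjx_2\le H$ and $|x|\asymp YZ$ force $|x_2|\gg YZ/J$, which is much larger than $H$. So $x$ determines $j$. Also $N(z)$ is the product of the $r-1$ smallest prime factors of $f(x)$. There are $O(1)$ ideals of this norm, each with $O(1)$ generators in $\cC(\rho)$.

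Given a large $T$, choose $Z$ so that $(YZ)^2\asymp T$ and all these points have $|x|^2<T$. Then $Z\gg T^{1/4}$, and
\[
|\Or_r(T)|\gg T^{1/2+\kappa/(4E)}(\log T)^{-r}.
\]
This proves the Main Theorem, with any $\eta<\kappa/(4E)$. \qed

\appendix

\section{Proof of Lemma \ref{normal}}\label{appA}

Here $\G$, $\Or$, and $f$ have their original meanings, and $D$ is the discriminant of $f$. The square of a parabolic element is unipotent. As $\G$ is non-elementary, some $\G$-conjugate of it has a different fixed line. So there are independent vectors $e_0,e_1\in\Z^2$ and an integer $n\ge1$ such that the maps
\[
t_i(s):x\mapsto x+s[e_i,x]e_i\qquad(i=0,1)
\]
belong to $\G$ whenever $s\in n\Z$. Put $M=2n\,|D\,[e_0,e_1]|$.

By primitivity there is a $v\in\Or$ with $(f(v),M)=1$. The vector $v$ is primitive, since a prime dividing it would divide $f$ on the whole orbit. If $[e_0,v]=0$, replace $v$ by its image under $t_1(M)$; if $[e_1,v]=0$, use $t_0(M)$. We may thus assume that both numbers are nonzero. Write
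\[
[e_0,v]=\rho_0c_0,\qquad[e_1,v]=\rho_1d_0,
\]
where $\rho_0,\rho_1$ are units of $\Z[1/M]$, and $c_0,d_0$ are positive integers prime to $M$. Define $\beta\in\GL_2(\Z[1/M])$ by
\[
x\beta^{-1}=\big([e_0,x]/\rho_0,\ [e_1,x]/\rho_1\big).
\]
Then $u_0=(c_0,d_0)=v\beta^{-1}$ is primitive.

In the new coordinates, $t_0(s)$ and $t_1(s)$ become
\[
(c,d)\mapsto(c,d+s\epsilon_0c)\qquad\text{and}\qquad(c,d)\mapsto(c+s\epsilon_1d,d),
\]
where $\epsilon_0,\epsilon_1$ are units of $\Z[1/M]$. Let $m$ be a power of $M$ so large that $m/\epsilon_0$ and $m/\epsilon_1$ lie in $n\Z$, and $m\Z^2\beta\subset M\Z^2$. Then $A$ and $B$ correspond to elements of $\G$, which gives (1). The new discriminant is $D(\det\beta)^2$, which gives (2). Finally $(u_0+m\Z^2)\beta\subset v+M\Z^2$, which gives (3). \qed

\section{Proof of Lemma \ref{vdc}}\label{appB}

We use van der Corput's estimate \cite[Theorems 5.9 and 5.13]{Ti}. Let $\ell\ge2$ and $L=2^{\ell-1}$. If $\psi$ is real and smooth, and $|\psi^{(\ell)}|\asymp\Lambda$ on $[J,2J]$, then
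\begin{equation}\label{vdcbound}
\frac1J\sum_{J<j\le2J}e(\psi(j))\ll\Lambda^{1/(2L-2)}+J^{-2/L}\Lambda^{-1/(2L-2)}.
\end{equation}

For large real $j$, the function $\vt(w_j)$ is a convergent power series in $1/j$ with leading term $1/(mj)$. So for fixed $\ell$ and large $J$, the function $\psi(j)=t\vt(w_j)$ has
\[
|\psi^{(\ell)}|\asymp\Lambda:=|t|J^{-\ell-1}.
\]
Since $J^{3/2}\le|t|\le Z^{10}=J^{O(1)}$, we can choose a bounded $\ell\ge2$ with $J^{-3/2}\le\Lambda\le J^{-1/2}$. The right side of \eqref{vdcbound} is then at most
\[
J^{-1/(4L-4)}+J^{-2/L+3/(4L-4)}.
\]
Both exponents are negative for $L\ge2$, and the lemma follows. \qed

\begin{thebibliography}{GMPP26}

\bibitem[Bea68]{Be} A.~F. Beardon, The exponent of convergence of Poincar\'e series, \emph{Proc. London Math. Soc.} (3) 18 (1968), 461--483.

\bibitem[BGS10]{BGS} J. Bourgain, A. Gamburd, and P. Sarnak, Affine linear sieve, expanders, and sum-product, \emph{Invent. Math.} 179 (2010), 559--644.

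\bibitem[BK14]{BK2} J. Bourgain and A. Kontorovich, On the local-global conjecture for integral Apollonian gaskets, \emph{Invent. Math.} 196 (2014), 589--650.

\bibitem[BK15]{BK1} J. Bourgain and A. Kontorovich, The affine sieve beyond expansion I: thin hypotenuses, \emph{Int. Math. Res. Not.} (2015); arXiv:1307.3535.

\bibitem[BV12]{BV} J. Bourgain and P.~P. Varj\'u, Expansion in $\SL_d(\Z/q\Z)$, $q$ arbitrary, \emph{Invent. Math.} 188 (2012), 151--173.

\bibitem[Col90]{Co1} M.~D. Coleman, The distribution of points at which binary quadratic forms are prime, \emph{Proc. London Math. Soc.} (3) 61 (1990), 433--456.

\bibitem[Col92]{Co2} M.~D. Coleman, The distribution of points at which norm-forms are prime, \emph{J. Number Theory} 41 (1992), 359--378.

\bibitem[Duk89]{Du} W. Duke, Some problems in multidimensional analytic number theory, \emph{Acta Arith.} 52 (1989), 203--228.

\bibitem[FoI97]{FoI} \'E. Fouvry and H. Iwaniec, Gaussian primes, \emph{Acta Arith.} 79 (1997), 249--287.

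\bibitem[FrI98]{FI} J. Friedlander and H. Iwaniec, The polynomial $X^2+Y^4$ captures its primes, \emph{Ann. of Math.} 148 (1998), 945--1040.

\bibitem[GMPP26]{GMPP} L. Grimmelt, J. Merikoski, M. Pandey, and A. Pascadi, Primes and the M\"obius function over quadratic polynomials, arXiv:2610.41356.

\bibitem[HB01]{HB} D.~R. Heath-Brown, Primes represented by $x^3+2y^3$, \emph{Acta Math.} 186 (2001), 1--84.

\bibitem[HR21]{HR} H.~A. Helfgott and M. Radziwi\l\l, Expansion, divisibility and parity, arXiv:2103.06853.

\bibitem[Iwa78]{Iw} H. Iwaniec, Almost-primes represented by quadratic polynomials, \emph{Invent. Math.} 47 (1978), 171--188.

\bibitem[JLL26]{JLL} Y. Jiang, Y.-K. Lau, and G. L\"u, An asymptotic formula for primes of the form $u^2+v^2+1$, arXiv:2611.12467.

\bibitem[Kon09]{Ko} A.~V. Kontorovich, The hyperbolic lattice point count in infinite volume with applications to sieves, \emph{Duke Math. J.} 149 (2009), 1--36; arXiv:0712.1391.

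\bibitem[KO12]{KO} A. Kontorovich and H. Oh, Almost prime Pythagorean triples in thin orbits, \emph{J. Reine Angew. Math.} 667 (2012), 89--131.

\bibitem[LO12]{LO} R.~J. Lemke Oliver, Almost-primes represented by quadratic polynomials, \emph{Acta Arith.} 151 (2012), 241--261.

\bibitem[Mer23]{Me} J. Merikoski, On Gaussian primes in sparse sets, arXiv:2302.11331.

\bibitem[NS10]{NS} A. Nevo and P. Sarnak, Prime and almost prime integral points on principal homogeneous spaces, \emph{Acta Math.} 205 (2010), 361--402; arXiv:0902.0692.

\bibitem[Ope26]{OAI} OpenAI, Weighted dilation graphs, smooth shifted primes and totient fibers, preprint (2026), github.com/openai/math.

\bibitem[Pil23]{Pi} C. Pilatte, Improved bounds for the two-point logarithmic Chowla conjecture, arXiv:2310.19357.

\bibitem[Sar07]{Sa} P. Sarnak, Letter to J. Lagarias about integral Apollonian packings, 2007.

\bibitem[Tit86]{Ti} E.~C. Titchmarsh, \emph{The Theory of the Riemann Zeta-Function}, 2nd ed., Oxford University Press, 1986.

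\bibitem[Zha20]{Zh} X. Zhang, On representation of integers from thin subgroups of $\SL(2,\Z)$ with parabolics, \emph{Int. Math. Res. Not.} (2020).

\end{thebibliography}

\end{document}
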